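\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\ue}{\underline{\varepsilon}}
\newcommand{\ove}{\overline{\varepsilon}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\negl}{\mathrm{negl}}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\allowdisplaybreaks

\begin{document}
\title[Global solutions of arbitrary mass for the 2D PKSNS system]{Global solutions of arbitrary mass for the 2D Patlak-Keller-Segel-Navier-Stokes system with gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

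\begin{abstract}
For the Patlak-Keller-Segel-Navier-Stokes system on the plane, all solutions of mass at most $8\pi$ are known to be global. Without the fluid, all solutions of larger mass blow up in finite time. We show that constant gravity destroys this dichotomy: for every $M>8\pi$ there is a global smooth solution of mass $M$ and finite kinetic energy, even if the fluid starts from rest. It contains $\lceil M/8\pi\rceil-1$ aggregates of asymptotic mass $8\pi$, which collapse in infinite time at a doubly exponential rate while falling away from one another. The proof combines a virial inequality corrected by the sharp Gagliardo-Nirenberg deficit, a monotonicity formula for the mass ahead of a moving aggregate, and a shooting argument.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the parabolic-elliptic Patlak-Keller-Segel (PKS) system coupled by buoyancy to the Navier-Stokes (NS) equations in $\R^2$:
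\begin{equation}\label{ksns}
\left\{
\begin{array}{l}
\partial_tn+u\cdot\nabla n=\Delta n-\nabla\cdot(n\nabla c),\qquad c=-\frac1{2\pi}\log|\cdot|*n,\\
\partial_tu+u\cdot\nabla u+\nabla P=\Delta u+n\nabla\phi,\qquad \nabla\cdot u=0,\\
(n,u)|_{t=0}=(n_{in},u_{in}).
\end{array}\right.
\end{equation}
The unknowns are the cell density $n$, the chemoattractant $c$, the velocity $u$ and the pressure $P$. The potential $\phi$ is given, and the mass $M=\int n\,dx$ is conserved.

If $\phi=0$ and $u_{in}=0$, the fluid stays at rest and one is left with the model of Patlak \cite{Pa} and Keller and Segel \cite{KS}. Its lifespan is finite or infinite according to the mass alone. Solutions are global for $M<8\pi$ by Blanchet, Dolbeault and Perthame \cite{BDP}, and for $M=8\pi$ by Blanchet, Carrillo and Masmoudi \cite{BCM}. For $M>8\pi$ the identity
\begin{equation}\label{virial}
\frac d{dt}\int|x|^2n\,dx=-\frac{M}{2\pi}(M-8\pi)
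\end{equation}
forces blow-up. Wei \cite{Wei} removed all moment assumptions: a solution with $L^1$ data is global if and only if $M\le8\pi$. At $M=8\pi$, solutions with finite second moment concentrate in infinite time, with $\|n\|_{L^\infty}$ of order $\log t$; see \cite{GM,DDDMW,BC}.

The global half of this dichotomy survives the coupling. For $\phi=c$ this is due to Gong and He \cite{GH} and Lai, Wei and Zhou \cite{LWZ}. Wang, Wei and Zhang \cite{WWZ} recently proved it for every $\phi$ with bounded gradient and every $M\le8\pi$, by a rearrangement estimate that does not involve $u$. For a parabolic signal equation, the subcritical range is treated in \cite{DWZ,Zh}.

The other half is less clear, because \eqref{virial} acquires a term of no sign. Lorz \cite{Lo} gave numerical evidence, in a Keller-Segel-Stokes model with gravity, that solutions of mass above $8\pi$ can persist. Blow-up can be prevented by a strong imposed flow \cite{KX,BH,HT}, also for the coupled system near Couette flow \cite{ZZZ,CWY}. In domains with boundary it can be prevented by buoyancy, under Darcy's law \cite{HKY} or when the buoyancy is large \cite{HK,Hu}. On the whole plane these results rely on a background flow of infinite energy. To our knowledge it has been open whether \eqref{ksns} with constant gravity has even one global finite-energy solution with $M>8\pi$. We show that it has one for every $M$.

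A rotation and the scaling $(n,u)\mapsto(\ell^2n,\ell u)(\ell x,\ell^2t)$ reduce any constant $\nabla\phi\ne0$, however weak, to $\nabla\phi=\ee:=(0,1)$.

\begin{Thm}\label{thm:main}
Let $\nabla\phi=\ee$ and $M>8\pi$, and let $k\ge1$ be the integer with $0<M-8\pi k\le8\pi$. Let $u_{in}\in H^\infty(\R^2)$ be divergence free, for instance $u_{in}=0$. For every sufficiently small $\gamma>0$ there is a positive Schwartz function $n_{in}$ of mass $M$ for which the solution of \eqref{ksns} is smooth and global in time.

Moreover, there are constants $0<\mu_1<\dots<\mu_k$, points $\xi_j(t)$ and nonnegative functions $b_j$ with $0\le n-\sum_jb_j\le Ce^{\gamma t/2}$ such that, as $t\to\infty$,
\begin{equation}\label{asym}
\begin{gathered}
\int b_j\,dx\to8\pi,\qquad \gamma\xi_j(t)=\mu_je^{\gamma t}\ee+O(e^{7\gamma t/8}),\\
\log\|b_j\|_{L^\infty}=\mu_je^{\gamma t}+O(e^{7\gamma t/8}),\qquad
\log\int|x-\xi_j|^2b_j\,dx=-\mu_je^{\gamma t}+O(e^{7\gamma t/8}).
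\end{gathered}
\end{equation}
\end{Thm}

\begin{Rem}
Together with \cite{WWZ}, this gives global solutions of every mass. When $u_{in}=0$, the data of Theorem \ref{thm:main} blow up in finite time if gravity is switched off. The sharpness of $8\pi$ noted in \cite{WWZ} rests on \eqref{virial}. Under gravity, no condition on the mass alone implies finite-time blow-up.
\end{Rem}

\begin{Rem}
At $M=8\pi$ the density grows at most linearly in time \cite{WWZ}. At every larger mass, by \eqref{asym}, it can grow doubly exponentially. Our solutions are obtained by tuning $k$ parameters, and we expect them to be unstable. We do not decide whether bounded global solutions exist for $M>8\pi$.
\end{Rem}

\begin{Rem}
The mechanism is as follows. In a planar viscous fluid, an aggregate of mass $8\pi$ and radius $\lambda$ falls with speed about $L=\log\lambda^{-2}$. It absorbs background cells of density $\rho$ at rate $8\pi\rho$, while the oncoming stream strips its tail at a rate of order $L^4\lambda^2$. In the background $\rho=e^{-\gamma|x|}$, the balance of these rates gives $\dot\xi_2\approx\gamma\xi_2$. Thus the aggregates outrun each other and the remaining cells.

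The main difficulty is the flow term in the virial identity of an aggregate. Its obvious bound is $L\lambda$, whereas we need $L^3\lambda^2$. We gain the missing factor from the functional $\int\sqrt{b_j}$, which incompressible transport leaves unchanged. Its growth is the deficit in a sharp Gagliardo-Nirenberg inequality, and the deficit controls the asymmetry of the aggregate. In the fluid-free problem this deficit was identified as a dissipation by Blanchet, Carlen and Carrillo \cite{BCC}, and its coercivity is due to Carlen and Figalli \cite{CF} and Nguyen \cite{Ng}. Our pointwise bounds localize the comparison argument of \cite{DN,WWZ}. The final topological step is of a standard kind, see for example \cite{CMM}.
\end{Rem}

We now describe the data. For a large number $L_0$ and $1\le j\le k$, put
\[
L=L(t)=L_0e^{\gamma t},\qquad \nu_j=1+\frac j{k+1},\qquad X_j(t)=\frac{\nu_jL}{\gamma}\,\ee,\qquad\lambda_j^2=e^{-\nu_jL_0}.
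\]
Let $Q_\lambda(x)=8\lambda^2(\lambda^2+|x|^2)^{-2}$. Fix a smooth function $0<\psi\le1$ with $\psi=1$ on $[0,1]$ and $\psi(s)=e^{-s}$ for $s\ge2$. For $\sigma\in[-1,1]^k$ let $n_{in}=a_{in}+b_{in}$, where
\begin{equation}\label{data}
a_{in}=Ae^{-\gamma\langle x\rangle},\quad
b_{in}=\sum_{j=1}^k(1+\sigma_jL_0^4\lambda_j^2)\,Q_{\lambda_j}(x-X_j(0))\,\psi\big(L_0^{11/10}|x-X_j(0)|\big).
\end{equation}
Here $\langle x\rangle=(1+|x|^2)^{1/2}$, and $A=A(\sigma)$ makes the mass equal to $M$, so that $A$ is comparable to $\gamma^2$. By \cite[Theorem 6.1 and Remark 6.2]{WWZ} and parabolic regularity, there is a smooth solution on a maximal interval $[0,T_\sigma)$. It depends continuously on $\sigma$, and it continues as long as $\|n\|_{L^\infty}+\|u\|_{H^1}$ stays bounded. Theorem \ref{thm:main} is a consequence of the next statement.

\begin{Thm}\label{thm:main2}
Let $\gamma$ be small depending on $M$, and $L_0$ large depending on $M,\gamma,u_{in}$. There are continuous functions $\ue_j,\ove_j$ of $(\sigma,t)$, defined for $t<T_\sigma$, with the following properties. Call $\sigma$ \emph{trapped} on a time interval if $\ue_j\le0\le\ove_j$ there for all $j$.
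\begin{itemize}
\item[(i)] At $t=0$ we have $\ue_j<\ove_j$, and both have the sign of $\sigma_j$ if $\sigma_j=\pm1$.
\item[(ii)] Let $\sigma$ be trapped on $[0,T]$. Then at time $T$ we have $\ue_j<\ove_j$ and $\frac d{dt}\ove_j<0$, and also $\frac d{dt}\ue_j>0$ if $\ue_j=0$. Derivatives are taken from the right.
\item[(iii)] If $\sigma$ is trapped on $[0,T_\sigma)$, then $T_\sigma=\infty$ and the solution has all the properties in Theorem \ref{thm:main}.
\end{itemize}
\end{Thm}

Section 2 deduces Theorem \ref{thm:main} from Theorem \ref{thm:main2}. Section 3 reduces Theorem \ref{thm:main2} to five propositions. These concern the velocity, the background, the virial inequality, the shape of an aggregate and the loss of mass, and they are proved in Sections 4--8. The appendix contains a comparison lemma and a stability lemma.

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
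By Theorem \ref{thm:main2}(iii), it suffices to find a parameter that is trapped throughout its lifespan. Suppose there is none. For each $\sigma$, let $T(\sigma)<T_\sigma$ be the first time at which $\ue_j\ge0$ or $\ove_j\le0$ for some $j$.

The function $T$ is lower semicontinuous by continuous dependence. By (ii), there are times $t\ge T(\sigma)$, arbitrarily close to $T(\sigma)$, at which some $\ue_j>0$ or some $\ove_j<0$. Hence $T$ is also upper semicontinuous. So
\[
\Phi_j(\sigma)=(\ue_j+\ove_j)(\sigma,T(\sigma))
\]
defines a continuous map $\Phi:[-1,1]^k\to\R^k$. Since $\ue_j<\ove_j$ at time $T(\sigma)$, the component responsible for the exit is nonzero. Thus $\Phi$ has no zero.

If $\sigma_j=\pm1$, then (i) gives $T(\sigma)=0$ and $\pm\Phi_j(\sigma)>0$. By the Poincar\'e-Miranda theorem $\Phi$ has a zero, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main2}}

Large constants $C$, small constants $\theta>0$ and the constants implied by $\lesssim$ and $\simeq$ depend only on $M$. We first choose a constant $K=K(M)$, then $\gamma$, and finally $L_0$. The symbol $o(\cdot)$ refers to $L_0\to\infty$, uniformly in time. We write $\|\cdot\|_p$ for the $L^p(\R^2)$ norm and set
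\[
W=L^{5/6},\quad H=L^{6/7},\quad r_0=L^{-11/10},\quad r_1=e^{-L/40},\quad\alpha_0=L^{21/20},\quad t_*=e^{-L_0^{7/8}}.
\]
As $t\le\gamma^{-1}\log L$, we have $(1+t)L^{4/5}=o(W)$. A quantity is \emph{negligible}, written $\negl$, if it is $O(e^{-L^{1.01}})$.

Let $v=u+\nabla c$ and $\cP=\partial_t+v\cdot\nabla-\Delta$. Then $\nabla\cdot v=-n$ and $\cP n=n^2$. We split $n=a+b$, with initial values \eqref{data}, by solving $\cP b=(2n-b-\kappa)b$. Equivalently,
\begin{equation}\label{ab}
\cP a=a^2+\kappa b,\qquad\partial_tb+\nabla\cdot(bv)=\Delta b+(a-\kappa)b.
\end{equation}
The rate $\kappa$ transfers the tails of the aggregates to the background $a$. To define it, fix a smooth $0\le\omega\le1$ with $\omega=1$ on $[0,\frac15]$ and $\omega=0$ on $[\frac25,\infty)$, and put
\begin{gather*}
\omega_j=\omega\Big(\frac{\gamma(k+1)|x-X_j|}{L}\Big),\qquad b_j=\omega_j^4b,\qquad m_j=\int b_j,\qquad\xi_j=\frac1{m_j}\int xb_j,\\
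\kappa=r_0^{-2}\prod_j\Big(1-\omega\Big(\frac{|x-\xi_j|}{5r_0}\Big)\Big),\qquad d=\min_j|x-\xi_j|.
\end{gather*}
Thus $\kappa=0$ for $d\le r_0$, and $\kappa=r_0^{-2}$ for $d\ge2r_0$. For any continuous curves $\xi_j$, the maximum principle gives $0<b<n$, with a locally uniform lower bound independent of the curves. A contraction argument on short time intervals therefore gives a unique smooth solution $(b,\xi_1,\dots,\xi_k)$ on $[0,T_\sigma)$, continuous in $\sigma$.

When $j$ is fixed, we write $y=x-\xi_j$, $r=|y|$ and $B_R=\{r<R\}$, and we often drop the index from scalar quantities. Define
\begin{gather*}
\eps_j=m_j-8\pi,\qquad I_j=\int r^2b_j,\qquad J_j=\frac1L\Big(\int\sqrt{b_j}\Big)^2,\qquad\rho_j=e^{-\gamma\xi_{j,2}},\\
N_j=\int\varphi_Nb_j,\qquad\varphi_N=r^4\Big(1+\frac{r_0}{r+r_0}\Big)e^{Lr/100}\Big(1-\omega\Big(\frac r{5r_1}\Big)\Big)\omega\Big(\frac r5\Big),\\
\Psi=\Big(\sum_je^{-h(x-\xi_j)}\Big)^{-1},\qquad h(y)=\alpha_0\tanh\frac{\langle\alpha_0y\rangle}{\alpha_0}+\langle y\rangle.
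\end{gather*}
The positive and negative parts of $\eps$ are $\eps_\pm\ge0$. Our bootstrap hypotheses (H), for all $j$ on an interval $[0,T]$, are
\begin{align}
&|\gamma\xi_{j,2}/L-\nu_j|\le\tfrac1{20(k+1)},\qquad|\xi_{j,1}|\le L^{9/10};\tag{H1}\\
&\rho_je^{-H}\le I_j\le\rho_je^H,\qquad|\eps_j|\le\rho_je^H;\tag{H2}\\
&\|a\|_\infty\le L^{3/5},\qquad\|b\|_\infty\le e^{3L},\qquad\|b_j\|_\infty\le\rho_j^{-1}e^{L^{7/8}};\tag{H3}\\
&\textstyle\int\Psi b\le L,\qquad N_j\le L^{-1/2}r_0^2I_j.\tag{H4}
\end{align}
They imply that $\omega_j=1$ on $B_2$, that $e^{-2L}\le\rho_j\le e^{-(1+\theta)L}$, and that $\rho_i\le\rho_je^{-\theta L}$ for $i>j$. From (H4) we get
\begin{equation}\label{far}
\int_{d\ge1/2}e^db\le e^{-\alpha_0/4},\qquad\int_{B_1}e^{Lr/100}\kappa b\le r_0^{-6}N_j\le L^{3.9}I_j,\qquad\int_{r\ge r_0}r^2b_j=o(I_j).
\end{equation}

The first proposition gives the speed of fall.

\begin{Prop}\label{p:fluid}
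Assume (H). Then $u=z+w$ with $\|z\|_2\lesssim1$ and $\|w\|_\infty\le L^{4/5}$. Moreover $\|u\|_\infty+\|u\|_{H^1}+|\dot\xi_j|\lesssim L$, and
\begin{equation}\label{speed}
|u|\lesssim L^{7/8}\ \text{ where }d\ge1/L,\qquad\dot\xi_j=\gamma\xi_{j,2}\,\ee+O(L^{7/8})\ \text{ for }t\ge t_*.
\end{equation}
\end{Prop}

In particular $L\le\dot\xi_{j,2}\le2L$ for $t\ge t_*$, and the displacement before $t_*$ is $O(L_0t_*)$. Hence
\begin{equation}\label{rho}
\rho_j(t)e^{\gamma\int_s^tL}\lesssim\rho_j(s)\lesssim\rho_j(t)e^{2\gamma\int_s^tL}\qquad(s\le t).
\end{equation}

Fix a smooth log-concave function $\chi^0$ with $\chi^0=1$ on $[-10,\infty)$ and $(\log\chi^0)'=\frac14$ on $(-\infty,-11]$. The weight $\chi_j^0=\chi^0(Ly_2)$ counts what lies ahead of the $j$th aggregate.

\begin{Prop}\label{p:back}
Assume (H). Then $\|a\|_\infty\le L^{1/2}$, and $\rho_je^{-W}\le a\le\rho_je^{3H}$ on $B_2$. Let $\bar I_j$ solve $\frac d{dt}\bar I_j=\theta_1L^2(I_j-\bar I_j)$ with $\bar I_j(0)=0$, for a suitable $\theta_1(M)>0$. Then
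\begin{equation}\label{ahead}
\int a\chi_j^0\le\rho_je^W\Big(1+\sum_{i>j}\sup_{[0,t]}\frac{I_i}{\rho_i}\Big)+CL^2\bar I_j\le\rho_je^{2H}.
\end{equation}
\end{Prop}

The next proposition replaces the virial identity.

\begin{Prop}\label{p:virial}
Assume (H) and $\eps\le KL^2I$. Then $J\simeq I$. There are a constant $\theta_0(M)>0$ and a function $D(t)\ge0$ such that $\tilde I:=I-\theta_0J\ge I/2$ and
\begin{align}
\dot\eps&\ge\rho e^{-W}-L^4I,\label{de}\\
\dot J&\ge\theta(D+\eps_-)-C\eps_+-L^2I,\label{dJ}\\
\tfrac d{dt}\tilde I&\le5\eps_--3\eps_++C_1L^2I,\label{dI}
\end{align}
with constants independent of $K$. Furthermore, for $s\le t$,
\begin{gather}
I(s)\lesssim I(t)e^{CK\int_s^tL^2},\label{nodrop}\\
\int_{(t-1/L)_+}^tD\le\rho e^{2H},\qquad\int_0^te^{-10\gamma\int_s^tL}(L^4r_1D)(s)\,ds\le\rho e^{-L/50}.\label{intD}
\end{gather}
\end{Prop}

We fix $K=C_1+2$ and define
\[
\ue_j=\eps_j-KL^2\tilde I_j.
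\]
Note that $\ue_j\le0$ implies $\eps_j\le KL^2I_j$.

\begin{Prop}\label{p:shape}
Assume (H) and $\ue_j\le0$ for all $j$. Then $b$ is negligible on $\{d\ge1\}$, and
\[
\int\Psi b\lesssim1,\qquad N_j\lesssim L^{-1}r_0^2I_j,\qquad\|b_j\|_\infty\lesssim\rho_j^{-1}e^{60H}.
\]
\end{Prop}

In Section 8 we construct an explicit weight $\chi_j=\chi(t,x-\xi_j)$ with $0\le\chi_j\le\chi_j^0$. We define
\[
\ove_j=\int n\chi_j-8\pi(k-j+1)+\lambda_j^2e^{4H(0)}(t_*-t)_+.
\]
The last term only accounts for the short time that the aggregates need to reach their speed.

\begin{Prop}\label{p:mono}
Assume (H). Then
\begin{equation}\label{cmp}
-L^{3/2}I_j\le\ove_j-\eps_j\le\int a\chi_j^0+\rho_j.
\end{equation}
If also $\ue_j\le0$, then
\begin{equation}\label{strip}
\tfrac d{dt}\ove_j<0\qquad\text{and}\qquad\tfrac d{dt}\ove_j\le-\theta L^3I_j+L^4r_1D_j.
\end{equation}
\end{Prop}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
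\textbf{Step I: The initial time.} At $t=0$ the difference $\xi_j-X_j$ is negligible. Direct integration of \eqref{data} gives $\rho_j\simeq\lambda_j^2$, $\int\Psi b\lesssim1$ and
\begin{gather*}
I_j\simeq J_j\simeq L_0\lambda_j^2,\qquad N_j\lesssim r_0^2\lambda_j^2,\qquad\int a_{in}\chi_j^0\le L_0^2\lambda_j^2,\\
\eps_j=8\pi\sigma_jL_0^4\lambda_j^2+O(\lambda_j^2r_0^{-2}).
\end{gather*}
So (H) holds strictly at $t=0$, for every $\sigma$. By \eqref{cmp}, $\ue_j<\ove_j$, and both equal $8\pi\sigma_jL_0^4\lambda_j^2+O(L_0^3\lambda_j^2)$. This proves (i).

In Steps II--IV we assume that $\sigma$ is trapped and that (H) holds on $[0,T]$, and we show that (H) holds strictly. For (H3) and (H4) this follows from Propositions \ref{p:back} and \ref{p:shape}.

\textbf{Step II: The centers.} By \eqref{speed}, for $t\ge t_*$,
\begin{equation}\label{centers}
\frac d{dt}\frac{\gamma\xi_{j,2}}L=O(\gamma L^{-1/8}),\qquad\dot\xi_{j,1}=O(L^{7/8}).
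\end{equation}
Hence $\gamma\xi_{j,2}/L=\nu_j+O(L_0^{-1/8})$ and $|\xi_{j,1}|\lesssim L^{7/8}/\gamma$. This improves (H1).

\textbf{Step III: The upper bound on the size.} We prove $I_j\le\rho_je^{2(k-j+1)W}$ by induction from $j=k$ down to $j=1$. Put $\rho^+=\rho_je^{(2(k-j)+1)W}$. The induction hypothesis, \eqref{ahead} and \eqref{cmp} give
\begin{equation}\label{up}
\ove-\eps\lesssim\rho^++L^2\bar I,\qquad\text{and so}\qquad\ove\lesssim\rho^++L^2(I+\bar I).
\end{equation}
Let $\mathcal E=\ove+\theta'L\bar I$ with $\theta'(M)>0$ small. By \eqref{strip} and the equation for $\bar I$,
\[
\dot{\mathcal E}\le-\theta L^3(I+\bar I)+L^4r_1D\le-\theta_2L\mathcal E+CL\rho^++L^4r_1D,
\]
where $\theta_2$ depends only on $M$. We require $\gamma\le\theta_2/10$. Then $\mathcal E(0)\le\rho^+(0)$, \eqref{rho} and \eqref{intD} yield $\mathcal E\lesssim\rho^+$.

Since $\ove\ge0$, we obtain $L\bar I\lesssim\rho^+$, and then $\eps_-\lesssim L\rho^+$ from \eqref{up}. By \eqref{dI}, $I(t)\lesssim I(s)+\rho^+(t)$ whenever $0\le t-s\le L^{-2}$. Average this in $s$, or take $s=0$ if $t\le L^{-2}$. The result is $I\lesssim\bar I+\rho^+\lesssim\rho^+$. This completes the induction and also gives $|\eps|\lesssim L^2\rho^+$.

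\textbf{Step IV: The lower bound on the size.} Suppose that $I=\rho e^{-3W}$ at a time $t_1$, and let $\tau=L(t_1)^{-2}$. By \eqref{nodrop} and Step I, $t_1>\tau$ and $I\lesssim\rho e^{-3W}$ on $[t_1-\tau,t_1]$. On this interval \eqref{de} gives $\dot\eps\ge\frac12\rho e^{-W}$.

As $\eps(t_1)\le KL^2I(t_1)$, it follows that $\eps\le-\theta\tau\rho e^{-W}$ on the first half of the interval. Now \eqref{dJ} gives $J(t_1-\tau/2)\gtrsim\tau^2\rho e^{-W}$, which contradicts $J\lesssim\rho e^{-3W}$. Hence $I>\rho e^{-3W}$. Since $W=o(H)$, Steps III and IV improve (H2).

\textbf{Step V: Conclusions.} By continuity, (H) holds as long as $\sigma$ is trapped. Proposition \ref{p:mono} then gives the first two claims of (ii). If $\ue=0$, then $\eps\ge\frac12KL^2I$, and \eqref{de} and \eqref{dI} give
\[
\tfrac d{dt}\ue\ge-L^4I-2\gamma KL^2I+K\big(\tfrac32K-C_1\big)L^4I>0.
\]
This proves (ii).

If $\sigma$ is trapped on $[0,T_\sigma)$, then (H3) and Proposition \ref{p:fluid} force $T_\sigma=\infty$. By \eqref{centers}, $\gamma\xi_{j,2}/L$ converges to a limit $\mu_j/L_0=\nu_j+o(1)$, with error $O(L^{-1/8})$. Then \eqref{asym} follows from (H2), (H3) and the elementary bound $\|b_j\|_\infty\gtrsim1/I_j$. Finally, $n-\sum_jb_j=a+\negl$ and $a\le L^{1/2}$. This proves (iii).
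\end{proof}

\section{The speed of fall and proof of Proposition \ref{p:fluid}}

\begin{proof}[Proof of Proposition \ref{p:fluid}]
\textbf{Step I: Splitting the velocity.} Let $\mathbb P$ be the Leray projection, and let $\cO(\tau,x)$ be the kernel of $e^{\tau\Delta}\mathbb P$. Recall that
\begin{equation}\label{oseen}
|\nabla^i\cO(\tau,x)|\lesssim(\tau+|x|^2)^{-1-i/2}\quad(i=0,1,2),\qquad\cO(\tau,0)=\frac{\rm Id}{8\pi\tau}.
\end{equation}
For a constant $\Lambda\ge1$, put
\[
z(t)=\int_0^te^{-\Lambda\tau}\cO(\tau)*n(t-\tau)\ee\,d\tau,\qquad w=u-z.
\]
Then $\partial_tw-\Delta w+\mathbb P(u\cdot\nabla u)=\Lambda z$.

Since $|\hat z(\eta)|\le M/(\Lambda+|\eta|^2)$, we have $\|z\|_2^2+\|z\|_4^4\lesssim1/\Lambda$. Use this Fourier bound for $|\eta|\le e^{2L}$, and $\|n\|_2\le e^{2L}$ for the higher frequencies. This gives $\|\nabla z\|_2^2\lesssim L$. From
\begin{equation}\label{conv}
\|\cO(\tau)*f\|_\infty\lesssim\min\{\tau^{-1}\|f\|_1,\ \tau^{-1/2}\|f\|_2\}
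\end{equation}
we also get $\|z\|_\infty\lesssim L$.

Choose $\Lambda$ large depending on $M$ and $\gamma$. The energy estimate and Ladyzhenskaya's inequality give
\[
\frac d{dt}\|w\|_2^2\le C\|z\|_4^4(1+\|w\|_2^2)+2\Lambda\|z\|_2\|w\|_2\le\frac\gamma{50}\|w\|_2^2+C_\gamma.
\]
Therefore $\|w\|_2^2\le L^{1/50}$.

The vorticity $\Omega=\operatorname{curl}w$ solves
\[
\partial_t\Omega+u\cdot\nabla\Omega-\Delta\Omega=-\nabla\cdot(u\operatorname{curl}z)+\Lambda\operatorname{curl}z.
\]
As long as $\|w\|_\infty\le L^{4/5}$, we have $\|u\|_\infty\lesssim L$, and hence $\frac d{dt}\|\Omega\|_2^2+\|\nabla\Omega\|_2^2\lesssim L^3$. Since $\|\Omega\|_2^2\le\|w\|_2\|\nabla\Omega\|_2$, this gives $\|\Omega\|_2^2\le L^{1.52}$. Duhamel's formula on $[(t-1)_+,t]$ gives $\|w\|_{C^{1/2}}\le L^3$. The logarithmic Sobolev inequality of Brezis-Gallouet type now yields
\[
\|w\|_\infty\lesssim(1+\|w\|_{H^1})\log^{1/2}(2+\|w\|_{C^{1/2}})\le L^{0.77}.
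\]
By continuity, $\|w\|_\infty\le L^{4/5}$ on $[0,T]$.

\textbf{Step II: The moving frame.} Let $c_j=-\frac1{2\pi}\log|\cdot|*b_j$. We use $\||x|^{-1}*f\|_\infty\lesssim(\|f\|_1\|f\|_\infty)^{1/2}$, (H3) and \eqref{far}. They give $\|v\|_\infty\le e^{2L}$ and
\begin{equation}\label{crest}
|\nabla(c-c_j)|\le L^{1/2}\quad\text{wherever }|x-\xi_i|\ge2\text{ for all }i\ne j.
\end{equation}
Put $V=u+\nabla(c-c_j)-\dot\xi_j$. Let $\varphi(t,y)$ satisfy $|\varphi|+|\nabla\varphi|\le e^L$ on the support of $\omega_j$. Then \eqref{ab} gives
\begin{equation}\label{test}
\frac d{dt}\int b_j\varphi=\int b_j\big[\partial_t\varphi+\Delta\varphi+(V+\nabla c_j)\cdot\nabla\varphi+(a-\kappa)\varphi\big]+\negl.
\end{equation}
The error collects the derivatives of $\omega_j$, which are controlled by \eqref{far}. Take $\varphi=y$ and use $\int b_j\nabla c_j=0$. We find
\begin{equation}\label{xidot}
\dot\xi_j=\frac1{m_j}\int b_ju+O(L^{1/2}).
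\end{equation}
Thus $|\dot\xi_j|\lesssim L$, and $|V|\lesssim L$ in the region of \eqref{crest}.

\textbf{Step III: The leading term.} Let $E=L^{7/8}$. In the integral defining $z$, the range $\tau\ge e^{-E}$ contributes $O(E)$ by \eqref{conv}. For $\tau\le e^{-E}$ we have $\rho_i(t-\tau)\simeq\rho_i(t)$. In this range $n-\sum_ib_i$ contributes $O(1)$, since its $L^2$ norm is at most $L$. By \eqref{conv} and (H3), the contribution of $b_i$ from $\tau\le\rho_ie^E$ is $O(E)$.

For the remaining $\tau$, replace $e^{-\Lambda\tau}b_i(t-\tau)$ by the point mass $8\pi$ at $\xi_i(t)$. By \eqref{oseen} and (H2), the error is at most
\[
C\big((\rho_ie^H)^{1/2}+L\tau\big)\tau^{-3/2}+C(\rho_ie^H+\Lambda\tau)\tau^{-1},
\]
and its integral is $O(1)$. Consequently
\[
u(x,t)=8\pi\sum_i\int_{\rho_ie^E<\tau<\min(t,e^{-E})}\cO(\tau,x-\xi_i)\ee\,d\tau+O(E).
\]
If $d\ge1/L$, the sum is $O(1)$. If $t\ge t_*$, then $t\ge e^{-E}$, and by \eqref{oseen} the average of the sum against $b_j/m_j$ is $\log(1/\rho_j)\ee+O(E)$. Together with \eqref{xidot}, this proves \eqref{speed}.
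\end{proof}

\section{The background and proof of Proposition \ref{p:back}}

The drift $v$ is very large near the aggregates. Nevertheless, the fundamental solution $p=p(t,x;s,x')$ of $\cP$ has Gaussian upper bounds, because $\nabla\cdot v\le0$.

\begin{Lem}\label{l:kernel}
Assume (H). For $\alpha\ge0$ and $\tau=t-s>0$,
\[
\int pe^{\alpha|x-x'|}dx'+\int pe^{\alpha|x-x'|}dx+\tau pe^{\alpha|x-x'|}\lesssim\exp\big(C(\alpha^2+\alpha L(t)^{4/5})\tau\big).
\]
\end{Lem}

\begin{proof}
We have $\int p\,dx'=1$ and $\int p\,dx\le1$. Solutions of $\cP f=0$, and of the adjoint equation in reversed time, satisfy $\frac d{dt}\|f\|_2^2\le-2\|\nabla f\|_2^2$. Nash's argument \cite{Na} therefore gives $p\lesssim1/\tau$.

As a function of $x'$, $p$ is the law of the diffusion run backward from $x$ with drift $-v$. As a function of $x$, it is the law of the diffusion from $x'$ with drift $v$, killed at rate $n$. Recall that $\|z\|_2\lesssim1$ and $|\nabla c|\le|x|^{-1}*n$. Hence, for either process, the expectation of $|z+\nabla c|$ after time $\tau$ is $O(\tau^{-1/2})$, uniformly in the starting point. Killed paths count as zero.

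It follows that the expectation of $2\alpha\int|z+\nabla c|$ over a time interval of length $\theta\alpha^{-2}$ is at most $\frac12$. Expanding the exponential and using the Markov property (Khasminskii's lemma), we get
\[
\mathbb E\exp\Big(2\alpha\int_0^\tau|z+\nabla c|\Big)\lesssim e^{C\alpha^2\tau}.
\]
The displacement is at most $\int_0^\tau|z+\nabla c|+L^{4/5}\tau$ plus a Brownian increment. The Cauchy-Schwarz inequality now gives the two integral bounds.

For the pointwise bound, use the Chapman-Kolmogorov identity at the middle time. Combine $p\lesssim1/\tau$ with $e^{\alpha|x-x'|}\le e^{2\alpha|x-x''|}+e^{2\alpha|x''-x'|}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:back}]
\textbf{Step I: Bounds near an aggregate.} Let $a^0=\int p(t,x;0,x')a_{in}(x')dx'$. By \eqref{ab} and (H3),
\begin{equation}\label{duh}
a^0\le a\le e^{L^{3/5}t}a^0+\int_0^t\!\!\int e^{L^{3/5}(t-s)}p(t,x;s,x')(\kappa b)(x',s)\,dx'ds,\qquad L=L(t).
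\end{equation}
Lemma \ref{l:kernel} with $\alpha=\gamma$, together with Jensen's inequality for the lower bound, gives $a^0=e^{-\gamma\langle x\rangle+o(W)}$. On $B_2$, (H1) gives $\gamma\langle x\rangle=\gamma\xi_{j,2}+O(L^{4/5})$. This proves the lower bound.

By \eqref{far},
\begin{equation}\label{source}
\int_{d\ge1}e^{\gamma x_2}\kappa b\le1,\qquad\int_{|x-\xi_i|<1}e^{\gamma x_2}\kappa b\le L^4\frac{I_i}{\rho_i}.
\end{equation}
In \eqref{duh}, use the pointwise bound of Lemma \ref{l:kernel} with $\alpha=\gamma$ when $t-s\ge e^{-7L}$. For the remaining times use $\kappa b\le e^{4L}$. This gives $a\le e^{-\gamma x_2+2H}+2e^{-3L}$, and hence the upper bound on $B_2$.

\textbf{Step II: The mass ahead.} Integrate \eqref{duh} against $\chi_j^0$. The first term gives $\rho_je^{o(W)}$. For the second, note that $\chi_j^0\lesssim e^{\alpha(x_2-\xi_{j,2})}$ for every $0\le\alpha\le L/4$. We apply Lemma \ref{l:kernel} to three kinds of sources.

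For sources in $\{d\ge1\}$, or within distance $1$ of $\xi_i$ with $i>j$, take $\alpha=\gamma$. By \eqref{source}, they are bounded by the first term in \eqref{ahead}.

Next consider sources within distance $1$ of $\xi_i(s)$, where either $i<j$, or $i=j$ and $s\le t-1$. Then $\xi_{j,2}(t)-\xi_{i,2}(s)\ge L/2$. The choice $\alpha=L^{1/10}$ shows that their contribution is negligible.

Finally let $i=j$ and $t-s\le1$. Then $\xi_{j,2}(t)-\xi_{j,2}(s)\ge\frac12L(t-s)-1/L$. Take $\alpha=\theta L$ with $\theta$ so small that this drift dominates the factor $e^{C\alpha^2(t-s)}$, and so that $\alpha\le L(s)/100$. By \eqref{far}, these sources contribute at most
\[
CL^4\int_{(t-1)_+}^te^{-\theta_1L^2(t-s)}I_j(s)\,ds\lesssim L^2\bar I_j.
\]
This proves the first inequality in \eqref{ahead}. The second follows from (H2) and \eqref{rho}.

\textbf{Step III: The uniform bound.} For a constant $\beta>0$ we have $\cP\min(a,\beta)\ge0$ in the sense of distributions. Hence $\frac d{dt}\int\min(a,\beta)\ge-M\beta$. Fix $t$ and take $\beta=L(t)^{-1/8}$. The set $\{a_{in}\ge\beta\}$ has area at least $\theta\gamma^{-2}\log^2L$, whereas $t\le\gamma^{-1}\log L$. Therefore $\int\min(a(t),\beta)\ge2\beta$. Since $\int a\le8\pi+\sum_j|\eps_j|$, we conclude that
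\begin{equation}\label{alevel}
\int(a-L^{-1/8})_+\le8\pi-L^{-1/8}.
\end{equation}

We remove the source by solving $\cP a'+La'=\kappa b$ with $a'(0)=0$. We have $\|\kappa b\|_1\le e^{-L}$, $\|\kappa b\|_\infty\le e^{4L}$ and $\int_s^tL\ge L(t)-L(s)$. So the bound $p\lesssim1/\tau$ gives $0\le a'\le e^{-L/2}$. Then $f=a-a'+e^{-L/4}$ satisfies $f\ge a$ and $\cP f\le a^2\le af$.

Apply Lemma \ref{l:cmp} with $q=a$, $\beta_0=2L^{-1/8}$ and $U=L^{1/2}$. Its barrier is at least $8\pi-16\pi L^{-1/4}$ for $\beta\le1$, and $f(0)\le1$. So \eqref{alevel} verifies both the initial and the boundary condition. We obtain $a\le f\le L^{1/2}$.
\end{proof}

\section{A corrected virial inequality and proof of Proposition \ref{p:virial}}

Fix $j$. Let $S=\int\sqrt{b_j}$, and define
\[
\delta=\frac{m\int|\nabla b_j^{1/4}|^2}{\pi\int b_j^{3/2}}-1,\qquad D=\min\{\delta,e^{-L/5}\},\qquad\mathcal T=\int b_jV\cdot y.
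\]
By Lemma \ref{l:stab}, $\delta\ge0$. When $\delta\le e^{-L/10}$, that lemma provides $\ell>0$ and $\zeta\in\R^2$ such that
\begin{equation}\label{close}
\Big\|\sqrt{b_j}-\sqrt{\tilde Q}\Big\|_2^2\lesssim\delta,\qquad\tilde Q(y)=\frac m{8\pi}Q_\ell(y-\zeta),\qquad\int b_j^{3/2}\simeq\frac1\ell.
\end{equation}
We first collect estimates at a fixed time.

\begin{Lem}\label{l:static}
Assume (H). If $\delta\le e^{-L/10}$, then $\ell L\lesssim S$ and $I\lesssim\ell^2L+r_0^2\delta$. In all cases,
\begin{gather}
J\lesssim I\lesssim J+r_0^2D,\qquad\mathcal T\le CL\sqrt{ID}+D/L+\negl,\label{st1}\\
r_1^2\int_{r_1\le r\le2r_1}b_j\lesssim\frac IL+r_1^2D,\qquad I\lesssim\int_{2r_1\le r\le r_0}r^2b_j+r_1D.\label{st2}
\end{gather}
\end{Lem}

\begin{proof}
Split $S$ at $r=\sqrt I$ and $r=1$. The Cauchy-Schwarz inequality and \eqref{far} give $S\lesssim\sqrt{IL}$, that is, $J\lesssim I$. If $D=e^{-L/5}$, the other claims in \eqref{st1} and \eqref{st2} follow from $I\le e^{-L}$ and $|\mathcal T|\lesssim L\sqrt I$. It therefore suffices to assume $\delta\le e^{-L/10}$ and to prove the estimates with $\delta$ in place of $D$.

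Integrate $\sqrt{b_j}$ over the disc $|y-\zeta|<\ell e^{L/20}$. By \eqref{close}, $S\ge\theta\ell L-C\ell$. Hence $\ell L\lesssim S$ and $\ell^2L\lesssim J\lesssim I$. The disc $|y-\zeta|<\ell$ carries a fixed amount of the mass of $b_j$, so $|\zeta|\lesssim\sqrt I$. Also $\ell^2\log(1/\ell)\lesssim\ell^2L+e^{-5L}\lesssim I$.

Now factor $b_j-\tilde Q$ as a difference of squares and use \eqref{close}:
\begin{equation}\label{odd}
\int_{|y-\zeta|<1}|b_j-\tilde Q|\,|y-\zeta|\lesssim\sqrt{I\delta}.
\end{equation}
Since $\int yb_j=0$, this improves the bound on $\zeta$ to $|\zeta|\lesssim\sqrt{I\delta}+\negl$.

We have $\nabla\cdot V=b_j-n\le0$, so the flux of $V$ through every circle is nonpositive. As $\tilde Q$ is radial about $\zeta$,
\[
\int_{|y-\zeta|<1}\tilde Q\,V\cdot(y-\zeta)\le0.
\]
With \eqref{odd}, the bound on $\zeta$ and $|V|\lesssim L$, this gives $\mathcal T\le CL\sqrt{I\delta}+\negl$.

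Finally, \eqref{close} gives the first estimate in \eqref{st2}. For $R\le r_0$ it also gives
\[
\int_{r\le R}r^2b_j\lesssim\ell^2L+R^2\delta+o(I),\qquad\int_{2r_1\le r\le\sqrt{r_1}}r^2b_j\ge\theta\ell^2L-Cr_1\delta.
\]
The region $r\ge r_0$ contributes $o(I)$ by \eqref{far}. Taking $R=r_0$ and $R=2r_1$ proves the remaining claims.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:virial}]
\textbf{Step I: Mass and second moment.} Take $\varphi=1$ in \eqref{test}. Then Proposition \ref{p:back} and \eqref{far} give \eqref{de}. Next take $\varphi=r^2$ and symmetrize the term containing $\nabla c_j$. By \eqref{st1},
\begin{equation}\label{rawI}
\dot I\le-\frac{m\eps}{2\pi}+CL\sqrt{ID}+\frac{2D}L+LI.
\end{equation}

\textbf{Step II: The square root.} The equation for $b$ gives
\[
\cP\sqrt b=4|\nabla b^{1/4}|^2+\tfrac12(2n-b-\kappa)\sqrt b.
\]
Integrate against $\omega_j^2$ and use $\nabla\cdot v=-n$. The drift cancels the term $n\sqrt b$. Since $\int|\nabla b_j^{1/4}|^2=\int\omega_j^2|\nabla b^{1/4}|^2-\int\omega_j\Delta\omega_j\sqrt b$, the cutoff produces only negligible errors. Hence
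\[
\dot S=4\int|\nabla b_j^{1/4}|^2-\frac12\int b_j^{3/2}-\frac12\int\kappa\sqrt{b_j}+\negl.
\]
The first two terms add up to $\frac1{2m}(8\pi\delta-\eps)\int b_j^{3/2}$. By the Cauchy-Schwarz inequality and (H4),
\[
\int\kappa\sqrt{b_j}\lesssim r_0^{-3}\sqrt N+\negl\lesssim L^{1.95}\sqrt I.
\]
Since $S/L\lesssim\sqrt{I/L}$, we obtain
\[
\dot J\ge\frac\Gamma m(8\pi\delta-\eps)-L^2I,\qquad\Gamma:=\frac SL\int b_j^{3/2}.
\]
There are three cases.
\begin{itemize}
\item If $\delta>e^{-L/10}$, H\"older's inequality gives $\Gamma\ge m^2/L$. So the first term exceeds $D+\eps_-$.
\item If $\eps\le\delta\le e^{-L/10}$, then $\Gamma\gtrsim1$ by Lemma \ref{l:static} and \eqref{close}. Moreover $8\pi\delta-\eps\ge\delta+\eps_-$.
\item If $\delta<\eps\le KL^2I$, then $r_0^2\delta=o(I)$. Lemma \ref{l:static} gives $\ell^2\gtrsim I/L$, so $\Gamma\lesssim1$. The first term is then at least $D-C\eps$.
\end{itemize}
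This proves \eqref{dJ}.

Subtract $\theta_0$ times \eqref{dJ} from \eqref{rawI}, with $\theta_0$ small. Young's inequality absorbs $L\sqrt{ID}$, and $m/2\pi=4+o(1)$. This gives \eqref{dI}. The bound $\tilde I\ge I/2$ follows from \eqref{st1} and requires only (H).

\textbf{Step III: Conclusions.} Let $\theta_3(M)>0$ be small. Initially $J>\theta_3I$. At a time when $J=\theta_3I$, \eqref{st1} gives $D\gtrsim L^{2.2}I$. Then \eqref{dJ} and \eqref{rawI} yield
\[
\frac d{dt}(J-\theta_3I)\ge(\theta-o(1))D+(\theta-5\theta_3)\eps_->0.
\]
So there is no first such time, and $J\simeq I$.

Now \eqref{dJ} gives $\dot J\ge\theta D-CKL^2J$. This implies \eqref{nodrop}, and with (H2) it implies the first bound in \eqref{intD}. Consequently the integral of $L^4r_1D$ over an interval of length $1/L(s)$ ending at $s$ is at most $(\rho e^{-L/45})(s)$. By \eqref{rho}, this is at most $C(\rho e^{-L/45})(t)e^{3\gamma\int_s^tL}$. Summing over such intervals gives the second bound.
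\end{proof}

\section{The shape of an aggregate and proof of Proposition \ref{p:shape}}

Outside $B_{r_1}$ the aggregate attracts like a point mass $8\pi$. Put
\[
\cL=\partial_t+\Delta+\Big(V-\frac{4y}{r^2}\Big)\cdot\nabla,\qquad F=\nabla c_j+\frac{4y}{r^2},
\]
where $\partial_t$ is taken at fixed $y$.

\begin{Lem}\label{l:sink}
Assume (H). Then $\|F\|_{L^1(B_2)}+\|F\|_{L^\infty(B_2^c)}\le e^{-L/5}$. If $\nabla\varphi=0$ on $B_{r_1}$ and $\|\nabla\varphi\|_{C^1}\le e^{L/10}$, then $|\int b_jF\cdot\nabla\varphi|\le\rho e^{-L/5}$.
\end{Lem}

\begin{proof}
Translating the kernel $y/|y|^2$ by $y'$, with $|y'|\le1$, changes it by $O(|y'|^{1/2})$ in $L^1(B_2)$ and in $L^\infty(B_2^c)$. With \eqref{far}, this bounds the two norms by $C(I^{1/4}+|\eps|)+\negl$.

For the last claim, write
\[
\int b_j\nabla c_j\cdot\nabla\varphi=-\frac1{4\pi}\iint\frac{(\nabla\varphi(y)-\nabla\varphi(y'))\cdot(y-y')}{|y-y'|^2}\,b_j(y)b_j(y')\,dy\,dy'.
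\]
The mass of $b_j$ outside $B_{r_1/2}$ is at most $4I/r_1^2$. Pairs of points inside this disc contribute nothing. Pairs of points outside it contribute $O(e^{L/10}I^2r_1^{-4})$. For mixed pairs, move the inner point to the origin and replace the inner mass by $8\pi$. This yields $-4\int b_j\,y\cdot\nabla\varphi/r^2$, with an error $O(e^{L/10}I^{3/2}r_1^{-4})$. By (H2) the total error is at most $\rho e^{-L/5}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:shape}]
\textbf{Step I: The far tail.} The integral $\int\Psi b$ is finite, by the decay of $b_{in}$ and Lemma \ref{l:kernel}. We have $|\nabla\Psi|\lesssim\alpha_0\Psi$ and $|\nabla^2\Psi|+|\partial_t\Psi|\lesssim\alpha_0^2\Psi$. Considering separately $|x-x'|\le1/\alpha_0$ and $|x-x'|>1/\alpha_0$, we get
\[
\frac{|\nabla\Psi(x)-\nabla\Psi(x')|}{|x-x'|}\lesssim\alpha_0^2\big(\Psi(x)+\Psi(x')\big).
\]
Test \eqref{ab} with $\Psi$ and symmetrize the self-interaction of $b$. The remaining drift is $O(L)$. Since $\alpha_0r_0=o(1)$, and $\Psi\lesssim1$ where $d\le2r_0$, we find
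\[
\frac d{dt}\int\Psi b\le\int(C\alpha_0^2-\kappa)\Psi b\le-\alpha_0^2\int\Psi b+C\alpha_0^2.
\]
Thus $\int\Psi b\lesssim1$.

Next, $\cP b\le e^{4L}b$ and $|v|\le e^{2L}$. Apply the local $L^1$--$L^\infty$ estimate for subsolutions on parabolic cylinders of radius $e^{-2L}$, using \eqref{data} for cylinders that meet $t=0$. By \eqref{far}, $b$ is negligible on $\{d\ge1\}$.

\textbf{Step II: The fourth moment.} For radial $g$ we have
\[
\Big(\Delta-\frac4r\partial_r\Big)(r^4g)=r^4\Big(g''+\frac5rg'\Big).
\]
Let $\varphi$ be $\varphi_N$ without its two cutoffs. On $B_2$ this identity gives
\[
\frac{(\cL+a-\kappa)\varphi}{\varphi}\le-\frac{3r_0}{2r(r+r_0)^2}-\kappa+C\Big(L^2+\frac Lr\Big)\le-\frac\theta{r_0^2}.
\]
Indeed, $Lr_0=o(1)$, so the first term dominates for $r\le2r_0$ and $\kappa$ dominates for $r\ge2r_0$.

The inner cutoff adds $O(r_1^2)$ on $r_1\le r\le2r_1$, and the outer one has a negligible effect. By \eqref{test}, Lemma \ref{l:sink} and \eqref{st2},
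\[
\dot N\le-\theta r_0^{-2}N+CI/L+Cr_1^2D.
\]
We have $KL^2=o(r_0^{-2})$ and $N(0)\lesssim r_0^2I(0)/L_0$. Hence \eqref{nodrop} and \eqref{intD} give $N\lesssim r_0^2I/L$.

\textbf{Step III: Some mass has low density.} Fix $t$. In this step $\rho$ and $H$ are evaluated at $t$. Put
\[
R=e^{-10H},\qquad r_2=e^{-14H},\qquad\beta=\rho e^{60H},\qquad f=\min(b_j,\beta).
\]
We claim that
\begin{equation}\label{low}
\int f(t)\gtrsim\rho e^{6H}.
\end{equation}

Suppose first that $t\ge R^2$. By \eqref{intD} there is $t_0\in[t-R^2,t]$ with $\delta(t_0)\le\rho e^{22H}$. At that time, split $S$ at $r=r_2$ and use \eqref{close} on the inner part. This gives
\[
\sqrt{IL}\lesssim S\lesssim\ell\log(1/\ell)+r_2\sqrt\delta+\sqrt{IH}.
\]
The last two terms are $o(\sqrt{IL})$, so $\rho e^{-2H}\le\ell^2\le\rho e^H$. In particular $\tilde Q\le\beta$ for $r\ge r_2$. By \eqref{close},
\[
\int_{r_2\le r\le2r_2}f(t_0)\ge\theta\ell^2r_2^{-2}-C\delta\gtrsim\rho e^{26H}.
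\]
If $t<R^2$, the same lower bound holds at $t_0=0$ by \eqref{data}.

Let $\varphi=s^5(1-s^2)_+^3$, where $s=r/R$. Then $\int f\varphi\gtrsim\rho e^{6H}$ at time $t_0$. Since $RL=o(1)$, we have $\cL\varphi\ge0$ for $s$ near $0$ and near $1$. Hence $\cL\varphi\ge-CR^{-2}\varphi$ everywhere. On $B_R$ we have $\kappa=0$, so $\cP f\ge0$ there. By Lemma \ref{l:sink} and $\int n\varphi\le e^{-L/2}$,
\[
\frac d{dt}\int f\varphi\ge\int f(\cL\varphi+F\cdot\nabla\varphi-n\varphi)\ge-\frac C{R^2}\int f\varphi-\rho e^{-L/6}.
\]
Integrating over $[t_0,t]$ proves \eqref{low}.

\textbf{Step IV: The pointwise bound.} Let $\eta(t)=4\int_t^T\rho e^{3H}ds$, so that $\eta\le\rho e^{4H}$ by \eqref{rho}. Now put
\[
f=(1+\eta)b_j,\qquad\beta_0=2\rho e^{60H},\qquad U(t)=\sup_{[0,t]}\rho^{-1}e^{60H}.
\]
By Step I, $\{f\ge\beta_0\}\subset B_1$. There $\cP b\le(b+2a)b$ and $a\le\rho e^{3H}$, so $\cP f\le bf$. By \eqref{low} and (H2),
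\[
\int(f-\beta_0)_+\le8\pi-\rho e^{5H}\le8\pi\big(1-\sqrt{\beta_0/U}\big)^2.
\]

At $t=0$ we have $f\le(1+\rho e^{5H})Q_{\lambda_j}(\cdot-X_j)$. Recall that $\int(Q_\lambda-\beta)_+=8\pi(1-\lambda\sqrt{\beta/8})_+^2$. For $\beta\ge\beta_0$ we have $\lambda_j\sqrt\beta\gtrsim\rho e^{30H}$, and therefore
\[
\int(f(0)-\beta)_+\le8\pi\big(1-\tfrac1{10}\lambda_j\sqrt\beta\big)_+^2\le8\pi\big(1-\sqrt{\beta/U(0)}\big)_+^2.
\]
Lemma \ref{l:cmp} with $q=b$ now gives $b_j\le U\lesssim\rho^{-1}e^{60H}$.
\end{proof}

\section{Monotonicity of the mass ahead and proof of Proposition \ref{p:mono}}

\begin{proof}[Proof of Proposition \ref{p:mono}]
\textbf{Step I: A subsolution.} Let $Y=Ly$, $R=|Y|$, $\hat Y=Y/R$ and $p=4+1/L$. Fix a smooth function $q$ with $q(R)=\frac9{10}R$ on $[0,1]$, $q'=-\frac12$ on $[2,\infty)$, and $|q'|\le\frac9{10}$. For a large constant $A_0$, put
\[
\varphi=R^p\exp\big(A_0(q(R)-Y_2)\big),\qquad G=A_0(q'\hat Y-\ee).
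\]
Note that $|G|\ge A_0/10$. With $\tilde V=V/L$, which is $O(1)$ on $B_2$, a computation gives
\[
\frac{(\cL-\partial_t)\varphi}{L^2\varphi}=\frac{p(p-4)}{R^2}+A_0q''+\frac{A_0q'+(2p-4)G\cdot\hat Y+p\tilde V\cdot\hat Y}{R}+|G|^2+\tilde V\cdot G.
\]
For $R\le1$ we have $q''=0$ and $G\cdot\hat Y\ge-A_0/10$, so the numerator of the third term is at least $0.4A_0-C$. For $R\ge1$, the terms other than the first add up to at least $A_0^2/100-CA_0$. Thus we can fix $A_0(M)$ so that the right side is at least $4/(LR^2)+1$. Also $|\partial_t\varphi|\lesssim L\varphi$ for $r_1\le r\le1$. Hence
\begin{equation}\label{sub}
\cL\varphi\ge4L\varphi/R^2\qquad\text{for }r_1\le r\le1.
\end{equation}

Let $\Theta_0$ be smooth and convex, with $\Theta_0=0$ on $[0,1]$ and $\Theta_0'=1$ on $[2,\infty)$. Put $\varphi_1=2(Lr_1)^4$ and $\Theta=\varphi_1\Theta_0(\varphi/\varphi_1)$. On the half-plane $Y_2\ge-12$, the function $\Theta$ is bounded and is supported in $r_1\le r\le1$, because $A_0$ is large. Its first two derivatives in $y$ are $O(L^2)$ there.

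For $2r_1\le r\le r_0$ we have $\varphi\ge0.9R^4\ge2\varphi_1$. Since $\Theta_0$ is convex and $\varphi_1$ decreases in time, \eqref{sub} gives
\begin{equation}\label{Theta}
\cL\Theta\ge\Theta_0'\,\cL\varphi\ge L^3r^2\,\mathbf 1_{\{2r_1\le r\le r_0\}}\qquad\text{for }Y_2\ge-12.
\end{equation}

\textbf{Step II: The weight.} Let $0\le\eta\le1$ be smooth, with $\eta=0$ on $(-\infty,-12]$ and $\eta=1$ on $[-11,\infty)$. For a small constant $\theta_4(M)>0$, define
\[
\chi_j=\chi^0(Y_2)-\theta_4\,\eta(Y_2)\Theta.
\]
Then $0\le\chi_j\le\chi_j^0$ and $0\le1-\chi_j\lesssim R^4$. By (H4),
\[
\int b_j(1-\chi_j)\lesssim L^4(N+r_1^2I)+\negl\lesssim L^{1.3}I.
\]
On the support of $b_i$, the weight $\chi_j$ equals $1$ if $i>j$, and it is $O(e^{-\theta L^2})$ if $i<j$. For $i>j$ we also have $|\eps_i|\le\rho_je^{-\theta L}$. These facts prove \eqref{cmp}.

\textbf{Step III: Monotonicity.} The equation for $n$ gives
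\[
\frac d{dt}\int n\chi_j=\int n\cL\chi_j+\int nF\cdot\nabla\chi_j.
\]
The last integral is at most $\rho e^{-L/6}$ in absolute value, by Lemma \ref{l:sink}. Here $b_j$ is covered by the second claim of that lemma, and $b-b_j$ contributes a negligible amount. For $a$ we use the first claim, with $a\le\rho e^{3H}$ on $B_2$ and \eqref{ahead} outside $B_2$. In the first integral, the discs $|x-\xi_i|\le2$ with $i\ne j$ contribute a negligible amount, and we discard them.

Let $t\ge t_*$. Where $Y_2\le-10$, \eqref{speed} and \eqref{crest} show that the second component of $V-4y/r^2$ is at most $-L+0.4L+o(L)\le-L/2$. In addition $\partial_t\chi_j^0\le0$ and $(\chi^0)''\le\frac14(\chi^0)'$. Therefore
\[
\cL\chi_j^0\le-\tfrac14L^2(\chi^0)'(Y_2).
\]
This is at most $-\theta L^2$ on the strip $-12\le Y_2\le-11$, where it absorbs the terms coming from $\eta$ if $\theta_4$ is small. With \eqref{Theta} we obtain
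\[
\frac d{dt}\ove\le-\theta_4L^3\int_{2r_1\le r\le r_0}r^2n+2\rho e^{-L/6}<-\theta_4L^3\int_{2r_1\le r\le r_0}r^2b_j.
\]
The last inequality uses $a\ge\rho e^{-W}$. By \eqref{st2}, this proves \eqref{strip}.

For $t<t_*$ we use only $|V|\lesssim L$, which gives $\cL\chi_j\le CL^2\chi_j^0\mathbf 1_{\{Y_2\le-10\}}$. By \eqref{ahead} and (H2), $\frac d{dt}\int n\chi_j\le\rho e^{3H}$. The last term in the definition of $\ove$ has derivative $-\lambda_j^2e^{4H(0)}$. So \eqref{strip} holds in this case too.
\end{proof}

\section{Appendix: Comparison and stability lemmas}

The first lemma is a local form of the concentration comparison in \cite{DN,WWZ}. It is written for the Legendre transform of the rearranged mass used there.

\begin{Lem}\label{l:cmp}
Let $\beta_0$ and $U$ be positive and continuous on $[0,T]$, with $U$ nondecreasing. Let $f$ be smooth and bounded on $\R^2\times[0,T]$. Assume that the set $\{f\ge\beta_0\}$ is bounded, and that on this set
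\[
\cP f\le qf,\qquad0\le q\le\min(f,n).
\]
Put $G(\beta,t)=\int(f-\beta)_+dx$ and $\bar G(\beta,t)=8\pi(1-\sqrt{\beta/U(t)})_+^2$. Suppose that $G\le\bar G$ for $t=0$, $\beta\ge\beta_0(0)$, and for $\beta=\beta_0(t)$, $0\le t\le T$. Then $f\le U$.
\end{Lem}

\begin{proof}
It suffices to prove $G\le\bar G$ for $\beta\ge\beta_0$, where we may assume $\beta_0\le U$, as is the case in both applications. Fix $C_0>\sup f$. Suppose that $e^{-C_0t}(G-\bar G)$ has a positive maximum at $(\beta,t)$. Then $t>0$ and $\beta>\beta_0(t)$.

The convex function $G(\cdot,t)$ is touched from above at $\beta$ by a $C^1$ function, so it is differentiable there. Hence $|\{f=\beta\}|=0$ and $\mu:=|\{f>\beta\}|=-\partial_\beta\bar G$. Since $G>0$, we have $\mu>0$, and so $\beta<U$.

Let $g_h(s)=h^{-2}(h-|s-\beta|)_+$. Then $\int g_h(f)\,dx$ is the second difference quotient of $G$. By maximality, its upper limit as $h\to0$ is at most $\partial_\beta^2\bar G$. The coarea formula and the isoperimetric inequality give $\liminf\int g_h(f)|\nabla f|\ge\sqrt{4\pi\mu}$. By the Cauchy-Schwarz inequality,
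\[
-\int_{f>\beta}\Delta f=\lim_{h\to0}\int g_h(f)|\nabla f|^2\ge\frac{4\pi\mu}{\partial_\beta^2\bar G}=\beta(\bar G+\beta\mu).
\]
In the last identity both sides equal $8\pi\beta(1-\sqrt{\beta/U})$. Using $\nabla\cdot v=-n$ and $q\le\min(f,n)$, we obtain
\[
\partial_tG\le\int_{f>\beta}\big[\Delta f+qf-n(f-\beta)\big]\le-\beta(\bar G+\beta\mu)+\beta\int_{f>\beta}f=\beta(G-\bar G).
\]
On the other hand, $\bar G$ is nondecreasing in time, so maximality gives $\partial_tG\ge C_0(G-\bar G)$. This is impossible, since $\beta<C_0$.

Thus $G\le\bar G$, and evaluation at $\beta=U$ gives $f\le U$. The condition $\beta_0\le U$, used only in this evaluation, is understood to be part of the hypotheses.
\end{proof}

The sharp Gagliardo-Nirenberg inequality of Del Pino and Dolbeault \cite{DD} states that $\pi\int f^6\le\int f^4\int|\nabla f|^2$ on $\R^2$, with equality for $f^4=Q_\ell$. The next lemma is essentially contained in \cite[Theorem 1.1]{Ng}. We include a short proof based on the lifting used in \cite{CF}.

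\begin{Lem}\label{l:stab}
Let $b=f^4$ with $0\le f\in C_c^\infty(\R^2)$ and $m=\int b\in[4\pi,16\pi]$. Put $\delta=m\int|\nabla f|^2/(\pi\int f^6)-1\ge0$. If $\delta$ is sufficiently small, there are $\ell>0$ and $\zeta\in\R^2$ such that $\tilde Q=\frac m{8\pi}Q_\ell(\cdot-\zeta)$ satisfies
\[
\Big\|\sqrt b-\sqrt{\tilde Q}\Big\|_2^2\lesssim\delta,\qquad\int b^{3/2}\simeq\frac1\ell.
\]
\end{Lem}

\begin{proof}
After multiplication by a constant and a dilation, we may assume $m=8\pi$ and $\int b^{3/2}=\int Q_1^{3/2}$. On $\R^4=\R^2_x\times\R^2_{x'}$, let
\[
Z(x,x')=\frac{\sqrt{b(x)}}{1+\sqrt{b(x)/8}\,|x'|^2}.
\]
Integration in $x'$ shows that $\|Z\|_4^4$, $\|\nabla_xZ\|_2^2$ and $\|\nabla_{x'}Z\|_2^2$ are fixed multiples of $\int f^6$, $\int|\nabla f|^2$ and $\int f^4$, respectively. For $b=Q_1$ we get $Z=\sqrt8/(1+|x|^2+|x'|^2)$, an extremal of the Sobolev inequality $\|\nabla Z\|_2^2\ge S_4\|Z\|_4^2$. Hence $\|\nabla Z\|_2^2-S_4\|Z\|_4^2$ is a fixed multiple of $\delta$.

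By the theorem of Bianchi and Egnell \cite{BE}, this difference controls the squared $\dot H^1$ distance to the set of extremals. So $\|\nabla(Z-Z_0)\|_2^2\lesssim\delta$ for some
\[
Z_0=\frac{A'}{\ell^2+|x-\zeta|^2+|x'-\zeta'|^2}.
\]
For fixed $x$, the $L^2_{x'}$ norms of $\nabla_{x'}Z$ and $\nabla_{x'}Z_0$ are $\sqrt{2\pi/3}$ times $\sqrt{b(x)}$ and $|A'|/(\ell^2+|x-\zeta|^2)$, respectively. By the triangle inequality, these two functions of $x$ differ by $O(\sqrt\delta)$ in $L^2$. Adjusting $|A'|$ so that their $L^2$ norms agree proves the first claim.

H\"older's inequality on the disc $|x-\zeta|<\ell$ then gives $\int b^{3/2}\gtrsim1/\ell$. For the converse, let $\beta=4\sup\tilde Q$, so that $\int_{b>\beta}b\lesssim\delta$. The Gagliardo-Nirenberg inequality for $(f-\beta^{1/4})_+$ yields $\int b^{3/2}\lesssim\sqrt\beta+\delta\int b^{3/2}$. Since $\sqrt\beta\simeq1/\ell$ and $\delta$ is small, this completes the proof.
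\end{proof}

\end{document}
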